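\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\bg}{\bar g}
\newcommand{\LS}{\mathrm{LS}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\av}{av}

\title{Sharp asymptotics of the spectral gap and log-Sobolev constant\\ of the four-dimensional hierarchical $|\varphi|^4$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the relaxation rate of the Glauber dynamics of the weakly coupled hierarchical $n$-component $|\varphi|^4$ model in four dimensions. At distance $t\downarrow0$ from the critical point on the high temperature side, the spectral gap and the log-Sobolev constant are both asymptotic to $Ct(-\log t)^{-(n+2)/(n+8)}$. This proves the asymptotic form conjectured by Bauerschmidt and Bodineau and identifies its exponent. We also obtain exact asymptotics at the critical point and throughout the critical window, with universal scaling profiles. The microscopic dynamics enters these formulas through a single effective mobility $\Gamma<1$. The results hold for every $n\geq1$ and every block side $L\geq2$.
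\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

The Glauber dynamics of a spin system slows down near a critical point. One reason is static: the total spin has large fluctuations, and this forces the relaxation time to be at least the susceptibility. The physical theory of critical dynamics \cite{HH} predicts that, from the upper critical dimension on, any further slowing down is by a constant factor only. Sharp results exist for mean-field models \cite{DLP,BM}. For the Ising and one-component $\varphi^4$ models on $\mathbb Z^d$, the log-Sobolev constant has been bounded in terms of the susceptibility \cite{BD1,BD2}, but not with the predicted order near the critical point.

For the four-dimensional hierarchical $|\varphi|^4$ model with large block side and weak coupling, Bauerschmidt and Bodineau \cite[Theorem~1.1]{BB1} showed that the spectral gap at distance $t$ from the critical point obeys
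\begin{equation}\label{e:BB}
c_1t(-\log t)^{-\delta\theta}\leq\gamma\leq c_2t(-\log t)^{-\theta},\qquad \theta=\frac{n+2}{n+8},
\end{equation}
for some constant $\delta\geq1$. They conjectured that $\gamma\sim Ct(-\log t)^{-z}$ with a universal exponent $z\geq\theta$, whose value they left open. Their lower bound was extended to the log-Sobolev constant in \cite[Example~2.7]{BB2}; see also the survey \cite{BBD}. To our knowledge these are the best bounds available. In this paper we prove the conjecture with $z=\theta$, for both constants, and we continue the asymptotics through the critical point.

\medskip

The loss in \eqref{e:BB} arises because each renormalisation step is estimated by the worst value of a Hessian. At scale $j$ this costs a factor $1+O(g_j)$, and the running coupling constant $g_j\asymp1/j$ is not summable. We condition instead on the exact block averages. When the average of a block is displaced, the corrections to the displacements of its sub-blocks add up to zero. The first order term therefore cancels and the remaining losses are summable. What is left at large scales is a finite renormalisation of the mobility, for which we prove matching upper and lower bounds.

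Conditioning on block averages is the basis of the martingale and two-scale methods \cite{LY,GOVW}. Variational descriptions of a mobility appear in \cite{Spohn}. The way we compare minimisers at successive scales is borrowed from homogenisation theory \cite{AKM}. Our passage from variance to entropy uses the transport inequality of \cite{CE,BK} and a centring argument in the spirit of Rothaus \cite{Rothaus}.

\medskip

Section~\ref{sec:ren} describes the renormalised measures. Section~\ref{sec:lift} contains the induction behind the spectral gap, Section~\ref{sec:mob} constructs the mobility, and Section~\ref{sec:lsi} contains the induction for the entropy. The main theorems are deduced in Section~\ref{sec:proofs}. The equilibrium estimates that we need are proved in Appendix~\ref{app:rg}.

\subsection{Spectral gap and log-Sobolev constant}

Let $\Lambda$ be a finite set and let $\mu\propto e^{-H(\varphi)}d\varphi$ be a probability measure on spin fields $\varphi=(\varphi_i)_{i\in\Lambda}$ with $\varphi_i\in\R^n$. It is reversible for the Glauber (Langevin) dynamics $d\varphi=-\nabla H(\varphi)\,dt+\sqrt2\,dB$. The spectral gap $\gamma$ and the log-Sobolev constant $\gamma^{\LS}$ are the largest constants such that
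\begin{equation}
\var_\mu(F)\leq\frac1\gamma\,\mu(|\nabla F|^2),\qquad
\ent_\mu(F^2)\leq\frac2{\gamma^{\LS}}\,\mu(|\nabla F|^2),
\end{equation}
where $\ent_\mu(f)=\mu(f\log f)-\mu(f)\log\mu(f)$. It suffices to consider \emph{test functions}, by which we mean bounded $C^1$ functions with bounded gradient. In terms of the susceptibility $\chi=|\Lambda|^{-1}\var_\mu(\sum_i\varphi_i^1)$, one always has
\begin{equation}\label{e:trivial}
\gamma^{\LS}\leq\gamma\leq1/\chi .
\end{equation}

\subsection{Hierarchical Laplacian}

Fix an integer $L\geq2$ and let $\Lambda=\Lambda_N\subset\mathbb Z^4$ be a cube of side $L^N$. For $0\leq j\leq N$, let $\cB_j$ be its partition into blocks of side $L^j$. Every block of $\cB_{j+1}$ has $M=L^4$ \emph{children} in $\cB_j$. Let $Q_j$ be the operator that averages a field over each block of $\cB_j$. As in \cite{BB1,BBS}, the hierarchical Laplacian is
\begin{equation}
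-\Delta_H=\sum_{j=1}^NL^{-2(j-1)}(Q_{j-1}-Q_j).
\end{equation}

\subsection{Model and results}

For $g>0$ and $\nu\in\R$, the hierarchical $|\varphi|^4$ model is defined by
\begin{equation}
H(\varphi)=\frac12(\varphi,-\Delta_H\varphi)+\sum_{i\in\Lambda_N}\Big(\frac g4|\varphi_i|^4+\frac\nu2|\varphi_i|^2\Big).
\end{equation}
We write $\gamma_N(\nu)$, $\gamma^{\LS}_N(\nu)$ and $\chi_N(\nu)$ for the quantities above, and set $\beta=(n+8)(1-L^{-4})$. In all three theorems, $n\geq1$ and $L\geq2$ are arbitrary and $g>0$ is sufficiently small, depending on $n$ and $L$.

\begin{theorem}\label{thm:main}
There are constants $\nu_c$, $a>0$ and $\Gamma\in(0,1)$, depending on $g,n,L$, with the following property. Let $w_N=a^{-1}(\beta N)^{\theta-1/2}L^{-2N}$. If $N\to\infty$ and $t\to0$ with $t/w_N\to+\infty$, then
\begin{equation}
\gamma_N(\nu_c+t)\sim\gamma_N^{\LS}(\nu_c+t)\sim\frac{\Gamma}{\chi_N(\nu_c+t)}
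\sim\Gamma a\Big(\frac{2\log L}{\beta}\Big)^{\theta}\,t\,(-\log t)^{-\theta}.
\end{equation}
\end{theorem}

This includes the case in which the infinite volume limit is taken first. The constant $\Gamma$ is the effective mobility. It is defined in \eqref{e:Gamma} and satisfies $1-O(g^{1/4})\leq\Gamma<1$. Thus the bound $\gamma\leq1/\chi$ has the right order but not the right constant.

The scale $w_N$ is the width of the critical window. For $s\in\R$, let $\gamma_*(s)$ and $\gamma_*^{\LS}(s)$ be the spectral gap and the log-Sobolev constant of the probability measure
\begin{equation}
\sigma_s(dz)\propto e^{-\frac14|z|^4-\frac s2|z|^2}\,dz\qquad(z\in\R^n).
\end{equation}

\begin{theorem}\label{thm:window}
If $N\to\infty$ and $t/w_N\to s\in\R$, then, with the same constants,
\begin{equation}
\gamma_N(\nu_c+t)\sim\frac{\Gamma\,\gamma_*(s)}{\sqrt{\beta N}\,L^{2N}},\qquad
\gamma_N^{\LS}(\nu_c+t)\sim\frac{\Gamma\,\gamma^{\LS}_*(s)}{\sqrt{\beta N}\,L^{2N}}.
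\end{equation}
In particular, both are of order $N^{-1/2}L^{-2N}$ at the critical point.
\end{theorem}

The bounds \eqref{e:BB} are stated in \cite{BB1} for $t\geq cL^{-2N}$. For $n>4$ the point $t=cL^{-2N}$ lies inside the window, so by Theorem~\ref{thm:window} the upper bound in \eqref{e:BB} requires the stronger restriction $t\geq cw_N$. The following bound needs no restriction of this kind.

\begin{theorem}\label{thm:uniform}
There is $c=c(n,L)>0$ such that, for all $N\geq1$ and all $\nu\geq\nu_c$,
\begin{equation}
c/\chi_N(\nu)\leq\gamma_N^{\LS}(\nu)\leq\gamma_N(\nu)\leq1/\chi_N(\nu).
\end{equation}
\end{theorem}

The equilibrium content of these theorems is known for large $L$. The asymptotics of the susceptibility are in \cite{BBS}, and the window and the limit law $\sigma_s$ of the average field were obtained by Michta, Park and Slade \cite{MPS}. Earlier renormalisation group analyses of hierarchical models include \cite{BS,GK}. We rederive what we use because we need bounds on the renormalised potential at all field values. Our results do not cover the Euclidean lattice, large $g$, or the ordered phase outside the window.

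Below, $c$ and $C$ denote positive constants that depend only on $n$ and $L$, unless a subscript indicates otherwise.

\section{Renormalised measures}\label{sec:ren}

\subsection{Hierarchical decomposition}

For $B\in\cB_j$, define the rescaled block spin
\begin{equation}
x_B=L^{-3j}\sum_{i\in B}\varphi_i\in\R^n,
\end{equation}
and let $\cF_j$ be the $\sigma$-algebra generated by $(x_B)_{B\in\cB_j}$. The children $b$ of a block $B$ satisfy $x_b=x_B/L+\zeta_b$, where $\zeta^B=(\zeta_b)_b$ belongs to
\[
Z=\Big\{\zeta\in(\R^n)^M:\sum_b\zeta_b=0\Big\}.
\]
In these variables $(\varphi,-\Delta_H\varphi)=\sum_{j\geq1}\sum_{B\in\cB_j}|\zeta^B|^2$. Set $u_0(x)=\frac g4|x|^4+\frac\nu2|x|^2$, and define recursively
\begin{align}
H_{j,y}(\zeta)&=\frac12|\zeta|^2+\sum_b\big(u_j(y+\zeta_b)-u_j(y)\big),\\
u_{j+1}(Ly)&=Mu_j(y)-\log\int_Ze^{-H_{j,y}(\zeta)}\,d\zeta+\text{constant},\label{e:rg}
\end{align}
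with the constant chosen so that $u_{j+1}(0)=0$. The functions $u_j$ are $O(n)$-invariant and smooth in $(x,\nu)$.

Let $\pi_{j,y}\propto e^{-H_{j,y}}d\zeta$ be the fluctuation measure on $Z$. Let $\mu_{j,x}$ be the $|\varphi|^4$ measure on one block $B$ of scale $j$, conditioned on $x_B=x$. Integrating out the fluctuation fields one scale at a time gives three facts.
\begin{itemize}
\item Given $\cF_{j+1}$, the $\zeta^B$ with $B\in\cB_{j+1}$ are independent, with laws $\pi_{j,x_B/L}$.
\item Given $\cF_j$, the fields $\varphi|_B$ with $B\in\cB_j$ are independent, with laws $\mu_{j,x_B}$.
\item The block spins $x=(x_B)_{B\in\cB_j}$ have energy
\begin{equation}\label{e:Hj}
\frac12(x,-\Delta_Hx)+\sum_Bu_j(x_B),
\end{equation}
where now $\Delta_H$ has $N-j$ scales.
\end{itemize}
The same facts hold for the sub-blocks under $\mu_{j,x}$, with \eqref{e:Hj} restricted to the affine space defined by the conditioning.

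We write $\E$ for the expectation under $\mu$ or $\mu_{j,x}$, according to context. The conditional expectation $F_j=\E(F|\cF_j)$ is a function of the block spins, and $\nabla_BF_j$ denotes its gradient in $x_B$. For $e\in\R^n$ set $S_e=e\cdot\nabla_yH_{j,y}(\zeta)$, and write $S_e^B$ for its value at $(y,\zeta)=(x_B/L,\zeta^B)$. Differentiation under the integral gives, for $B\in\cB_{j+1}$,
\begin{equation}\label{e:onestep}
e\cdot\nabla_BF_{j+1}=\frac1L\Big(\sum_{b\subset B}\E(e\cdot\nabla_bF_j|\cF_{j+1})-\cov(F_j,S_e^B|\cF_{j+1})\Big).
\end{equation}

\subsection{Renormalisation group flow}

Define the coupling constants by $u_j(x)=\frac12\nu_j|x|^2+\frac14g_j|x|^4+O(|x|^5)$ as $x\to0$. Set
\begin{equation}
\bg_j=\frac1{g^{-1}+\beta j},\qquad I_j=\{\nu\in\R:|\nu_k|\leq\bg_k^{2/5}\text{ for all }k<j\}.
\end{equation}
Thus $I_0=\R$. Note that $\sum_{l\geq k}\bg_l^{1+p}\leq C_p\bg_k^p$ for $p>0$.

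\begin{theorem}\label{thm:rg}
For $g$ small enough the following hold.
\begin{enumerate}
\item For $\nu\in I_j$ we have $g_j=\bg_j(1+O(\bg_j^{2/5}))$ and
\begin{equation}\label{e:class}
\sup_x|\nabla^5u_j(x)|\leq Cg_j^{5/2},\qquad\nabla^2u_j(x)\geq\nu_j+\tfrac12g_j|x|^2\quad(x\in\R^n).
\end{equation}
\item The set $I_{j+1}$ is a compact interval in the interior of $I_j$. The function $\nu\mapsto\nu_j$ is increasing on $I_j$ and maps $I_{j+1}$ onto $[-\bg_j^{2/5},\bg_j^{2/5}]$. For $j\geq1$, $|\nu_j|\leq C\bg_j^{2/5}$ on $I_j$.
\item The intervals $I_j$ shrink to a point $\nu_c$, at which $|\nu_j|\leq C\bg_j$. There is $a>0$ such that, uniformly in $\nu\in I_j$ as $j\to\infty$,
\begin{equation}\label{e:nuj}
\nu_j=(a+o(1))\,(\nu-\nu_c)\,L^{2j}(\beta j)^{-\theta}+O(1/j).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:pi}
Let $\nu\in I_{j+1}$, $y\in\R^n$ and $|e|=1$.
\begin{enumerate}
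\item[(a)] $H_{j,y}$ has its minimum $0$ at $\zeta=0$, $\nabla^2H_{j,y}\geq\frac12$, and $\pi_{j,y}(|\zeta|^2)\leq C$.
\item[(b)] $\pi_{j,y}(S_e^2)\leq C\kappa_j(y)^2$, where $\kappa_j(y)=g_j+g_j|y|/(1+g_j|y|^2)\leq2g_j^{1/2}$.
\item[(c)] $|S_e|\leq Cg_j^{1/2}H_{j,y}$ and $|S_e|\leq CH_{j,y}^{3/4}$.
\item[(d)] The density of $y+\zeta_b$ is at most $C_R$ on the ball of radius $R$. As $j\to\infty$, $\pi_{j,y}$ converges in total variation to the standard Gaussian measure on $Z$, uniformly in $\nu\in I_{j+1}$ and in bounded $y$.
\end{enumerate}
\end{lemma}

Both proofs are postponed to Appendix~\ref{app:rg}. By (b) and \eqref{e:onestep}, if $F$ is a test function and $\nu\in I_j$, then $F_j$ is a test function too.

\section{Induction on the Dirichlet form}\label{sec:lift}

In this section we bound the gradient of a conditional expectation by the Dirichlet form, with a constant that does not grow with the scale.

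\subsection{Lifts}

Fix a block $B$ of scale $j$ and $\nu\in I_j$. For fields on $B$ let $\langle v,v'\rangle=|B|^{-1}\sum_iv_i\cdot v_i'$, with norm $\|\cdot\|$. We identify vectors of $\R^n$ with constant fields. For a function $F$ of $\varphi|_B$, set
\begin{equation}
DF=L^{3j}\nabla F,\qquad\bar F(x)=\mu_{j,x}(F),\qquad\cD_F(x)=\mu_{j,x}(\|DF\|^2)=L^{2j}\mu_{j,x}(|\nabla F|^2).
\end{equation}
The normalisation is such that $D[h(x_B)]=\nabla h(x_B)$. For a block $b$ of scale $k$ we write $D_bF=L^{3k}\nabla_{\varphi|_b}F$ and $\cD_b=\E(\|D_bF\|^2|\cF_k)$, where the norm is that of $b$. Then
\begin{equation}\label{e:sumD}
\sum_{b\in\cB_k}\E\,\cD_b=L^{2k}\,\E|\nabla F|^2 .
\end{equation}

We call a square integrable random field $v$ a \emph{lift} of $e\in\R^n$ at $x$ if
\begin{equation}\label{e:lift}
e\cdot\nabla\bar F(x)=\mu_{j,x}\langle v,DF\rangle\qquad\text{for all test functions }F.
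\end{equation}
The case $F=h(x_B)$ shows that $\mu_{j,x}\langle v,e'\rangle=e\cdot e'$ for all $e'$. Lifts exist by Proposition~\ref{prop:cascade} below. All lifts of $e$ have the same orthogonal projection onto the $L^2$ closure of $\{DF\}$. This projection is the lift of minimal norm. It is linear in $e$ and we denote it by $v_j(x)e$. It can be chosen measurably in $x$, by orthonormalising a countable dense family of gradients. Define the symmetric $n\times n$ matrix $\cA_j(x)$ by
\begin{equation}
e'\cdot\cA_j(x)e=\mu_{j,x}\langle v_j(x)e',v_j(x)e\rangle .
\end{equation}
Then $\cA_j(x)\geq1$, and by the Cauchy--Schwarz inequality
\begin{equation}\label{e:CS}
|\nabla\bar F(x)|^2\leq\|\cA_j(x)\|\,\cD_F(x).
\end{equation}
We write $\av_b$ for the average over the sub-blocks $b$ of a given scale.

\begin{proposition}\label{prop:cascade}
Let $k\leq j$, $\nu\in I_j$, $x\in\R^n$ and $|e|=1$. There are $\cF_k$-measurable vectors $W_b\in\R^n$, indexed by the sub-blocks of scale $k$, such that under $\mu_{j,x}$,
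\begin{equation}\label{e:cascade}
e\cdot\nabla\bar F(x)=L^{k-j}\sum_b\E(W_b\cdot\nabla_bF_k)\quad\text{for all }F,\qquad
\E\av_b|W_b-e|^2\leq C\bg_k^{1/4}.
\end{equation}
\end{proposition}

\begin{corollary}\label{cor:A}
In the same setting, $1\leq\cA_j(x)\leq1+Cg^{1/4}\leq2$, and for any sub-block $b$ of scale $k$,
\begin{equation}\label{e:Asub}
e\cdot\cA_j(x)e\leq\E\big(e\cdot\cA_k(x_b)e\big)+C\bg_k^{1/8}.
\end{equation}
Moreover,
\begin{equation}\label{e:poincare}
\var_{\mu_{j,x}}(F)\leq2\cD_F(x).
\end{equation}
\end{corollary}

\begin{proof}
For $k=0$, the field $W$ is a lift of $e$, and its average over the block equals $e$ by the construction below. This gives the first claim. For general $k$, apply \eqref{e:lift} in each $b$ with the other sub-blocks frozen, and average over those. This shows that
\begin{equation}\label{e:composite}
\hat v|_b=v_k(x_b)W_b
\end{equation}
defines a lift of $e$. Its squared norm is $\E\av_b(W_b\cdot\cA_k(x_b)W_b)$, and all $x_b$ have the same law. Now \eqref{e:Asub} follows from \eqref{e:cascade} and $\cA_k\leq2$.

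For \eqref{e:poincare}, write $\var(F)=\sum_{k<j}\E\var(F_k|\cF_{k+1})$. By Lemma~\ref{lem:pi}(a) and the Bakry--\'Emery criterion, the $k$-th term is at most $2\sum_b\E|\nabla_bF_k|^2$. By \eqref{e:CS} and \eqref{e:sumD} this is at most $4L^{2k}\E|\nabla F|^2$. Finally, $4\sum_{k<j}L^{2k}\leq2L^{2j}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cascade}}

Let $k\leq l<j$. By Lemma~\ref{lem:pi}(a),(b), the functional $G\mapsto\cov_{\pi_{l,y}}(G,S_e)$ is bounded by $C\kappa_l(y)|e|$ times the $L^2$ norm of the gradient of $G$ on $Z$. The Riesz theorem gives a $Z$-valued vector field $w=w(e)$, linear in $e$, with
\begin{equation}
-\cov_{\pi_{l,y}}(G,S_e)=\pi_{l,y}(w\cdot\nabla G),\qquad\pi_{l,y}(|w|^2)\leq C\kappa_l(y)^2|e|^2.
\end{equation}
Start from $W_B=e$. For each child $b$ of a block $B'$ of scale $l+1$, set $W_b=W_{B'}+w_b(W_{B'})$, evaluated at $y=x_{B'}/L$ and $\zeta=\zeta^{B'}$. Iterating \eqref{e:onestep} gives the identity in \eqref{e:cascade}. Since $\sum_bw_b=0$, we have $\av_bW_b=e$ at every scale. It therefore remains to show that $\E\av_b|W_b|^2\leq1+C\bg_k^{1/4}$.

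The sequence $\sup_y\kappa_l(y)^2\asymp g_l$ is not summable. However, the field is near the maximiser $|y|\approx g_l^{-1/2}$ for only a few consecutive scales. To exploit this, we use the weights
\[
\omega_l(x)=\bg_k^{1/4}\,p(\bg_l^{3/4}|x|),\qquad p(r)=\frac{r^2}{1+r^2}.
\]
They satisfy $0\leq\omega_l\leq\bg_k^{1/4}$, $|\nabla\omega_l|\leq C\bg_l^{3/4}$ and $|\nabla^2\omega_l|\leq C\bg_l^{3/2}$. For $|e|=1$, expand the square below and use $\sum_b\zeta_b=\sum_bw_b=0$ to get
\begin{equation}\label{e:weight}
\pi_{l,y}\Big(\av_b\,(1+\omega_l(y+\zeta_b))|e+w_b|^2\Big)
\leq1+\omega_l(y)+C\big(\bg_l^{3/2}+\bg_l^{3/4}\kappa_l(y)+\kappa_l(y)^2\big).
\end{equation}
Put $r=\bg_l^{3/4}|y|$. Since $g_l|y|^2\geq r^2$ and $L\bg_{l+1}^{3/4}\geq\sqrt2\,\bg_l^{3/4}$,
\[
\kappa_l(y)^2\leq2g_l^2+C\bg_l^{1/2}\frac{r^2}{(1+r^2)^2},\qquad
\omega_{l+1}(Ly)-\omega_l(y)\geq\frac12\bg_k^{1/4}\frac{r^2}{(1+r^2)^2}.
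\]
For small $g$, the right-hand side of \eqref{e:weight} is thus at most $(1+C\bg_l^{5/4})(1+\omega_{l+1}(Ly))$. Hence $\Xi_l=\E\av_{b\in\cB_l}(1+\omega_l(x_b))|W_b|^2$ satisfies $\Xi_l\leq(1+C\bg_l^{5/4})\Xi_{l+1}$. As $\Xi_j\leq1+\bg_k^{1/4}$, we conclude that $\Xi_k\leq1+C\bg_k^{1/4}$. \qed

\section{Effective mobility}\label{sec:mob}

Let $\rho$ be the centred Gaussian measure on $\R^n$ with covariance $1+L^{-2}$ times the identity. By $O(n)$ symmetry, $\int\cA_k\,d\rho$ is a scalar. We define $\Gamma$ by
\begin{equation}\label{e:Gamma}
\frac1\Gamma=\liminf_{k\to\infty}\int\cA_k(x)\,\rho(dx)\qquad\text{at }\nu=\nu_c.
\end{equation}
Corollary~\ref{cor:A} gives $1-Cg^{1/4}\leq\Gamma\leq1$. The next two propositions show that $1/\Gamma$ is asymptotically the best constant in \eqref{e:CS}.

\begin{proposition}\label{prop:upper}
As $j\to\infty$,
\begin{equation}\label{e:upper}
\sup\{\|\cA_j(x)\|:\nu\in I_j,\ |x|\leq L^{j/2}\}\leq\Gamma^{-1}+o(1).
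\end{equation}
At $\nu=\nu_c$, the functions $\cA_j$ converge to $\Gamma^{-1}$ in $L^2_{\rm loc}(\R^n)$. Moreover $\Gamma<1$.
\end{proposition}

\begin{proposition}\label{prop:corrector}
Let $\delta>0$. There are a scale $k$ and, for $\nu$ near $\nu_c$, an $\R^n$-valued function $\psi$ of the field on a block of scale $k$, bounded in $C^1$ uniformly in $\nu$ and with $\bar\psi=0$, such that the corrected block spin
\begin{equation}\label{e:X}
X_B=x_B+L^{-3(j-k)}\sum_{b\in\cB_k,\,b\subset B}\psi(\varphi|_b)\qquad(B\in\cB_j)
\end{equation}
satisfies $\cD_{e\cdot X_B}(x)\leq\Gamma+\delta$ for all large $j$, all $\nu\in I_j$, $|x|\leq L^{j/2}$ and $|e|=1$.
\end{proposition}

Note that $D(e\cdot X_B)$ equals $e+D_b(e\cdot\psi)$ on $b$. Therefore
\begin{equation}\label{e:Theta}
\cD_{e\cdot X_B}(x)=\mu_{j,x}(\Theta(x_b)),\qquad\text{where }\Theta(x')=\mu_{k,x'}\big(\|e+D(e\cdot\psi)\|^2\big).
\end{equation}

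\subsection{Proof of Proposition~\ref{prop:upper}}

\begin{lemma}\label{lem:local}
Let $b$ be a sub-block of scale $k\geq1$, and let $j\geq2k$, $\nu\in I_j$ and $|x|\leq L^{j/2}$. Under $\mu_{j,x}$, we have $\E|x_b|\leq C$, and the density of $x_b$ is at most $C_R$ on the ball of radius $R$. The total variation distance between the law of $x_b$ and $\rho$ tends to $0$ as first $j\to\infty$ and then $k\to\infty$, uniformly in $\nu$ and $x$.
\end{lemma}

\begin{proof}
The spins of the ancestors of $b$ form a Markov chain $x^{(l)}=x^{(l+1)}/L+\zeta^{(l)}$ with $\E|\zeta^{(l)}|\leq C$. Hence $\E|x^{(l)}|\leq C+L^{l-j}|x|$. The density bound is Lemma~\ref{lem:pi}(d), applied to the last step.

Fix $m$ and let $j\geq2(k+m)$, so that $x^{(k)},\dots,x^{(k+m)}$ are tight. By Lemma~\ref{lem:pi}(d), the last $m$ increments can be replaced by independent Gaussian vectors of covariance $1-L^{-4}$, at a cost in total variation that vanishes as $k\to\infty$. The Gaussian chain has stationary law $\rho$, and after $m$ steps it is within $CL^{-m}$ of $\rho$.
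\end{proof}

\begin{lemma}\label{lem:usc}
For fixed $k$, $x$ and $|e|=1$, the function $\nu\mapsto e\cdot\cA_k(x)e$ is upper semicontinuous at $\nu_c$.
\end{lemma}

\begin{proof}
Let $\Pi=gL^{-k}\sum_i|\varphi_i|^2\,\varphi_i\cdot e$. Translating the field by a constant gives
\begin{equation}\label{e:Pi}
e\cdot\nabla\bar F(x)=\mu_{k,x}\langle e,DF\rangle-\cov_{\mu_{k,x}}(F,\Pi).
\end{equation}
The restriction of $F$ to the slice $\{x_b=x\}$ and its normal derivative can be chosen independently. Hence $e\cdot\cA_k(x)e=1+\|\Pi\|_{-1,\nu}^2$, where $\|\Pi\|_{-1,\nu}$ is the norm of the functional $\cov_{\mu_{k,x}}(\cdot,\Pi)$ with respect to the Dirichlet form $\cD$ on the slice.

Let $\mathcal L_\nu$ be the nonnegative generator of this form. It is essentially self-adjoint on $C_c^\infty$, and it has gap at least $\frac12$ by \eqref{e:poincare}. So for $\delta>0$ there is $\phi\in C_c^\infty$ on the slice with $\var(\Pi-\mathcal L_\nu\phi)\leq\delta^2$ at $\nu=\nu_c$. For every $\nu\in I_k$,
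\[
\|\Pi\|_{-1,\nu}\leq\cD_\phi^{1/2}+\big(2\var(\Pi-\mathcal L_\nu\phi)\big)^{1/2}.
\]
The right-hand side is continuous in $\nu$, and at $\nu_c$ it is at most $\|\Pi\|_{-1,\nu_c}+2\sqrt2\,\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Given $\delta>0$, choose a large $k$ with $\int\cA_k\,d\rho\leq\Gamma^{-1}+\delta$ at $\nu_c$. By Lemma~\ref{lem:usc} and Fatou's lemma, the same holds with $2\delta$ for all $\nu\in I_j$ once $j$ is large. Inserting this and Lemma~\ref{lem:local} into \eqref{e:Asub} proves \eqref{e:upper}.

At $\nu_c$, the matrix $\Gamma^{-1}+o(1)-\cA_j(x)$ is therefore nonnegative for $|x|\leq L^{j/2}$. By \eqref{e:Gamma}, its trace has $\rho$-integral at most $o(1)$. Since $\cA_j\leq2$, this gives convergence in $L^2(\rho)$, and so in $L^2_{\rm loc}$.

To see that $\Gamma<1$, let $\nu=\nu_c$ and consider \eqref{e:X} with $k=1$ and any $\psi$ with $\bar\psi=0$. Then $\bar X_B(x)=x$, so \eqref{e:CS} and \eqref{e:upper} give $\Gamma\leq\liminf_j\cD_{e\cdot X_B}(0)$. Let $\eta\geq0$ be a smooth cutoff equal to $1$ on a large ball. Since $\Pi$ is not constant on any slice, it has a truncation $\phi\in C_c^\infty$ with $\cov_{\mu_{1,x}}(\phi,\Pi)\geq c_\eta>0$ on the support of $\eta$. Take $\psi=-\epsilon\,\eta(x_b)(\phi-\bar\phi(x_b))\,e$. By \eqref{e:Theta} and \eqref{e:Pi},
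\[
\cD_{e\cdot X_B}(0)\leq1-2\epsilon c_\eta\,\E\eta(x_b)+O(\epsilon^2).
\]
By Lemma~\ref{lem:local} we can arrange that $\E\eta(x_b)\geq\frac12$ for all large $j$. Taking $\epsilon$ small gives $\Gamma<1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:corrector}}

The minimal lift is a gradient on each slice. The task is to approximate it by the gradient of a single function on the whole block. Until the end of the proof, $\nu=\nu_c$, and $o(1)$ refers to $k\to\infty$. For $R>1$ and a random field $v$ on a block of scale $k$, let
\[
\|v\|_R^2=\int_{|x|\leq R}\mu_{k,x}(\|v\|^2)\,dx.
\]

\begin{lemma}\label{lem:Psi}
For each unit vector $e$ there are test functions $\Psi=\Psi_k$ on a block of scale $k$ such that, for every $R$,
\begin{equation}
\|D\Psi-v_ke+\Gamma^{-1}e\|_R=o(1),\qquad\|\nabla\bar\Psi\|_R=o(1).
\end{equation}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:upper} there is $x_+$ in the unit ball with $\cA_{k+1}(x_+)=\Gamma^{-1}+o(1)$. We work under $\mu_{k+1,x_+}$. The children satisfy $\E|x_b|\leq C$. So by \eqref{e:cascade} and \eqref{e:upper}, the lift $\hat v$ in \eqref{e:composite} has squared norm at most $\Gamma^{-1}+o(1)$. The minimal lift is an orthogonal projection of $\hat v$ and has squared norm $\Gamma^{-1}+o(1)$. The two are therefore at distance $o(1)$. The minimal lift is a limit of gradients, and $W_b=e+o(1)$ in $L^2$. Hence there is a test function $F$ with
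\begin{equation}\label{e:Fapprox}
\E\sum_b\|D_bF-v_k(x_b)e\|^2=o(1).
\end{equation}

Fix two children $b$ and $b'$. By Markov's inequality, there is a configuration $\omega$ on the other children such that \eqref{e:Fapprox} holds conditionally on $\omega$, and such that $\xi=x_b+x_{b'}$, which is determined by $\omega$, satisfies $|\xi|\leq C$. Given $\omega$, the spin $x_b$ has density proportional to
\[
\exp\Big(-\tfrac12|x-x_+/L|^2-\tfrac12|\xi-x-x_+/L|^2-u_k(x)-u_k(\xi-x)\Big).
\]
By \eqref{e:class}, this probability density is at least $c_R>0$ on the ball of radius $R$, uniformly in $k$. Given also $x_b=x$, the fields on $b$ and $b'$ are independent with laws $\mu_{k,x}$ and $\mu_{k,\xi-x}$. Define
\[
\Psi(\varphi|_b)=\mu_{k,\xi-x_b}\big(F(\varphi|_b,\,\cdot\,,\omega)\big).
\]
By the chain rule and \eqref{e:lift} in the block $b'$,
\[
D\Psi=\mu_{k,\xi-x_b}(D_bF)-h,\qquad e'\cdot h=\mu_{k,\xi-x_b}\langle v_k(\xi-x_b)e',D_{b'}F\rangle\quad(e'\in\R^n).
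\]
Up to errors $o(1)$ in $\|\cdot\|_R$, we may replace $D_bF$ by $v_k(x_b)e$ and $D_{b'}F$ by $v_k(\xi-x_b)e$. This replaces $h$ by $\cA_k(\xi-x_b)e$, which is $\Gamma^{-1}e+o(1)$ in $\|\cdot\|_R$. The first claim follows. It implies that $e'\cdot\nabla\bar\Psi=\mu_{k,x}\langle v_ke',D\Psi\rangle$ equals $e'\cdot\cA_k(x)e-\Gamma^{-1}e'\cdot e$ up to $o(1)$ in $\|\cdot\|_R$, and this gives the second.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:corrector}]
Choose $\Psi$ as in Lemma~\ref{lem:Psi} for each vector of the standard basis, and collect these into an $\R^n$-valued function, again called $\Psi$. By linearity, the lemma holds for $e\cdot\Psi$ uniformly in $|e|=1$. Let $\eta$ be a smooth cutoff with $0\leq\eta\leq1$ and $|\nabla\eta|\leq2$, equal to $1$ for $|x|\leq R-1$ and to $0$ for $|x|\geq R$. Set
\[
\psi=\Gamma\,\eta(x_b)\,\big(\Psi-\bar\Psi(x_b)\big).
\]
Then $\bar\psi=0$ and
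\[
e+D(e\cdot\psi)=(1-\eta)e+\eta\,\Gamma v_ke+\Gamma\,\big(e\cdot(\Psi-\bar\Psi)\big)\nabla\eta+r,
\]
where $r$ vanishes for $|x_b|\geq R$ and $\|r\|_R=o(1)$. For $|x|\leq R-1$, the first three terms reduce to $\Gamma v_ke$, whose squared norm is at most $\Gamma+o(1)$ by \eqref{e:upper}. For $|x|>R-1$, we bound the third term by \eqref{e:poincare} and Lemma~\ref{lem:Psi}. For fixed $R$ and large $k$, this gives
\[
\Theta(x)\leq\Gamma+\delta/4+C\,1_{|x|>R-1}+h_k(x),
\]
where $h_k\geq0$ is supported in $\{|x|\leq R\}$ and $\int h_k\,dx=o(1)$.

For $\nu\neq\nu_c$, define $\psi$ by the same formula, with $\bar\Psi$ computed at $\nu$. At fixed $k$, the function $\Theta$ then converges uniformly to its value at $\nu_c$ as $\nu\to\nu_c$. By \eqref{e:Theta} and Lemma~\ref{lem:local}, for large $j$,
\[
\cD_{e\cdot X_B}(x)\leq\Gamma+\frac\delta2+\frac C{R-1}+C_R\int h_k\,dx.
\]
It remains to choose first $R$ and then $k$ large.
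\end{proof}

\section{Induction on log-Sobolev inequalities}\label{sec:lsi}

For the entropy we need to differentiate the conditional expectation of $F^2$. It equals $\bar F^2+q$, where $q(x)=\var_{\mu_{j,x}}(F)$. The first term is controlled by \eqref{e:CS}. For the second we prove a bound whose exponents match the quartic growth of the potential. Let $K_j=\log(1/\bg_j)$.

\begin{theorem}\label{thm:lsi}
For $\nu\in I_j$, $x\in\R^n$ and every test function $F$,
\begin{equation}\label{e:lsi}
\ent_{\mu_{j,x}}(F^2)\leq12\,\cD_F(x),\qquad|\nabla q(x)|\leq K_j\,q(x)^{1/4}\,\cD_F(x)^{3/4}.
\end{equation}
\end{theorem}

\subsection{One step of the induction}

Suppose that \eqref{e:lsi} holds at scale $k$. Let $f=F^2$, and work under $\mu$, or under $\mu_{j,x}$ with $j>k$. Tensorisation gives
\begin{equation}\label{e:tensor}
\E\ent(f|\cF_k)\leq12\sum_{b\in\cB_k}\E\,\cD_b.
\end{equation}
Next, apply \eqref{e:CS} and \eqref{e:lsi} in the block $b$ with the other blocks frozen, and average over those with H\"older's inequality. This gives
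\begin{equation}\label{e:gradf}
|\nabla_bf_k|\leq2\big(\|\cA_k(x_b)\|\,f_k\cD_b\big)^{1/2}+K_kf_k^{1/4}\cD_b^{3/4}.
\end{equation}
For $k=0$ we have $q=0$, so here and below the terms containing $K_0$ can be omitted.

\begin{lemma}\label{lem:top}
Assume \eqref{e:lsi} at scale $k$. Suppose that $-\Delta_H+\nu_k\geq\lambda>0$ on the directions in which the block spins $(x_b)_{b\in\cB_k}$ are free to vary. Then
\begin{equation}
\ent(f_k)\leq\Big(2\sup_x\frac{\|\cA_k(x)\|}{\lambda+cg_k|x|^2}+Cg_k^{-1/3}K_k^{4/3}\Big)\sum_{b\in\cB_k}\E\,\cD_b.
\end{equation}
\end{lemma}

\begin{proof}
Replacing $F$ by $(F^2+\epsilon)^{1/2}$, we may assume that $f$ is bounded below. By \eqref{e:class}, under a displacement $w$ the energy \eqref{e:Hj} exceeds its tangent plane by at least
\[
\sum_b\Big(\tfrac12(\lambda+cg_k|x_b|^2)|w_b|^2+cg_k|w_b|^4\Big).
\]
Apply Theorem~\ref{thm:tangent}. In the supremum over $w_b$, pair the first term of \eqref{e:gradf} with the quadratic cost and the second with the quartic cost. The claim follows from $\sup_r(rh-\frac\alpha2r^2)=h^2/(2\alpha)$ and $\sup_r(rh-\alpha r^4)\leq\alpha^{-1/3}h^{4/3}$.
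\end{proof}

The next bound is a variant of the weighted Pinsker inequalities of \cite{BV}.

\begin{lemma}\label{lem:cov}
Let $\nu\in I_{l+1}$, $\pi=\pi_{l,y}$ and $|e|=1$. For $f\geq0$,
\begin{equation}
|\cov_\pi(f,S_e)|\leq C\Big(g_l^{1/2}\pi(f)^{1/2}\ent_\pi(f)^{1/2}+\pi(f)^{1/4}\ent_\pi(f)^{3/4}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Normalise $\pi(f)=1$, and write $E=\ent_\pi(f)$ and $H=H_{l,y}$. Convexity gives $H(\zeta/2)\leq H(\zeta)/2$, and so $\pi(e^{H/2})\leq2^{\dim Z}$. The entropy inequality then gives $\pi(fH)\leq2E+C$. If $E\geq1$, the claim follows from $|S_e|\leq CH^{3/4}$ and Jensen's inequality.

If $E\leq1$, let $Y=\pm g_l^{-1/2}(S_e-\pi(S_e))$. By Lemma~\ref{lem:pi}(c), $\pi(e^{c|Y|})\leq C$. As $Y$ is centred, $\log\pi(e^{\tau Y})\leq C\tau^2$ for $0\leq\tau\leq c/2$. The entropy inequality gives $\pi(fY)\leq E/\tau+C\tau$, and we take $\tau=\frac c2\sqrt E$.
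\end{proof}

\subsection{Proof of Theorem~\ref{thm:lsi}}

The case $j=0$ is trivial. For $j\geq1$ we advance the induction by many scales at once. Let
\[
m=\min\big\{j,\lfloor\tfrac3{16}\log_L(1/\bg_j)\rfloor\big\},\qquad k=j-m.
\]
For small $g$ we have $m\geq1$, $\bg_k\leq2\bg_j$, and $|\nu_k|\leq\bg_k^{2/5}\leq\frac12L^{-2m}$. If $k>0$, then also $L^{2m}\geq L^{-2}\bg_j^{-3/8}$. Write $\cD=\cD_F(x)$. By \eqref{e:sumD}, $\sum_b\E\cD_b=L^{-2m}\cD$.

Under $\mu_{j,x}$, Lemma~\ref{lem:top} applies with $\lambda=\frac12L^{-2m}$. Together with \eqref{e:tensor} it gives
\[
\ent(f)\leq\Big(12L^{-2m}+8+Cg_k^{-1/3}K_k^{4/3}L^{-2m}1_{k>0}\Big)\cD.
\]
Since $\frac38>\frac13$, the last term in the bracket is at most $1$ for small $g$. The first is at most $3$. This proves the first bound in \eqref{e:lsi}.

For the second bound, we first estimate $\nabla\bar f$. Assume that $\bar f(x)=1$. Iterating \eqref{e:onestep} gives
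\begin{equation}\label{e:iter}
e\cdot\nabla\bar f(x)=L^{-m}\sum_{b\in\cB_k}\E(e\cdot\nabla_bf_k)-\sum_{l=k}^{j-1}L^{l-j}\sum_{B'\in\cB_{l+1}}\E\cov(f_l,S_e^{B'}|\cF_{l+1}).
\end{equation}
The first sum has $L^{4m}$ terms. By \eqref{e:gradf} and H\"older's inequality, its contribution is at most
\[
C\cD^{1/2}+K_kL^{-3m/2}1_{k>0}\,\cD^{3/4}\leq C(\cD^{1/2}+\cD^{3/4}).
\]

Let $E_l=\E\ent(f_l|\cF_{l+1})$, so that $\sum_lE_l\leq\ent(f)\leq12\cD$. Given $\cF_{l+1}$, the covariance indexed by $B'$ depends only on the conditional expectation of $f_l$ given $\zeta^{B'}$. The $\zeta^{B'}$ are conditionally independent, so the entropies of these conditional expectations sum to at most $\ent(f_l|\cF_{l+1})$. There are fewer than $L^{4(j-l)}$ blocks $B'$. By Lemma~\ref{lem:cov} and H\"older's inequality, the contribution of the second sum in \eqref{e:iter} is at most
\[
C\sum_{l=k}^{j-1}\big(\bg_j^{1/2}L^{j-l}E_l^{1/2}+E_l^{3/4}\big)\leq C\big(\cD^{1/2}+m^{1/4}\cD^{3/4}\big),
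\]
where we used $\bg_j^{1/2}L^m\leq1$. By homogeneity, every test function $F$ thus satisfies
\begin{equation}\label{e:crude}
|\nabla\bar f|\leq Cm^{1/4}\big(\bar f^{1/2}\cD_F^{1/2}+\bar f^{1/4}\cD_F^{3/4}\big).
\end{equation}

Apply \eqref{e:crude} to $\tilde F=F-\bar F(x_B)$. The conditional expectation of $\tilde F^2$ is $q$. By \eqref{e:CS} we have $\cD_{\tilde F}\leq C\cD_F$, and by \eqref{e:poincare} we have $q\leq2\cD_F$. Hence $|\nabla q|\leq Cm^{1/4}q^{1/4}\cD_F^{3/4}$. The constant $C$ does not depend on $j$, and $m\leq K_j$. So $Cm^{1/4}\leq K_j$ for small $g$, which completes the induction. \qed

\section{Proofs of Theorems~\ref{thm:main}--\ref{thm:uniform}}\label{sec:proofs}

We stop the flow at the scale $J=\max\{j\leq N:\nu\in I_j\}$. If $J<N$, then $|\nu_J|>\bg_J^{2/5}$. We shall use repeatedly that $g_j^{-1/3}K_j^{4/3}\leq C\bg_j^{-3/8}$ and that $\frac38<\frac25<\frac12$.

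\subsection{Estimates at the final scale}

\begin{lemma}\label{lem:convex}
If $\nu_J\geq g_J^{1/2}$, then $\E|x_B|^p\leq C_p\nu_J^{-p/2}$ for $B\in\cB_J$, and
\begin{gather}
\nu_J\leq\frac{L^{2J}}{\chi_N}\leq\nu_J\Big(1+\frac{Cg_J}{\nu_J^2}\Big),\label{e:chi}\\
\frac1{\gamma_N^{\LS}}\leq L^{2J}\Big(\sup_x\frac{\|\cA_J(x)\|}{\nu_J+cg_J|x|^2}+C\bg_J^{-3/8}1_{J>0}\Big).\label{e:LSconvex}
\end{gather}
\end{lemma}

\begin{proof}
The energy \eqref{e:Hj} at scale $J$ is even, and its Hessian is at least $\nu_J$. This gives the moment bounds. Let $T=\sum_Bx_B^1$, so that $\chi_N=L^{2J}\var(T)/|\cB_J|$. The Bakry--\'Emery criterion gives the first inequality in \eqref{e:chi}.

For the second, let $U=\sum_B\partial_1u_J(x_B)$. Since $\Delta_H$ annihilates constants, integration by parts gives $\E(TU)=|\cB_J|$ and $\E(U^2)=\sum_B\E\,\partial_1^2u_J(x_B)$. By \eqref{e:class},
\[
\E\,\partial_1^2u_J(x_B)\leq\nu_J+Cg_J\nu_J^{-1}+Cg_J^{5/2}\nu_J^{-3/2}\leq\nu_J+Cg_J\nu_J^{-1}.
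\]
Now use the Cauchy--Schwarz inequality. Finally, \eqref{e:LSconvex} follows from \eqref{e:tensor}, Lemma~\ref{lem:top} with $\lambda=\nu_J$, and \eqref{e:sumD}.
\end{proof}

When $J=N$, let $s_N=\nu_Ng_N^{-1/2}$ and let $\sigma^N$ be the law of $z=g_N^{1/4}x_\Lambda$. Its potential $U_N(z)=u_N(g_N^{-1/4}z)$ satisfies, by \eqref{e:class},
\begin{equation}\label{e:UN}
U_N(z)=\tfrac14|z|^4+\tfrac12s_N|z|^2+O(g_N^{5/4}|z|^5),\qquad\nabla^2U_N\geq s_N+\tfrac12|z|^2.
\end{equation}

\begin{lemma}\label{lem:window}
Suppose that $J=N$ and $|s_N|\leq S$. For a test function $F$, let $G(z)=\bar F(g_N^{-1/4}z)$. Then
\begin{align}
\var_\mu(F)&\leq\var_{\sigma^N}(G)+2L^{2N}\mu(|\nabla F|^2),\\
\ent_\mu(F^2)&\leq\ent_{\sigma^N}(G^2)+C_S\,\bg_N^{-3/8}L^{2N}\mu(|\nabla F|^2).
\end{align}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{e:poincare}. The entropy is convex and homogeneous of degree one, hence subadditive. With \eqref{e:lsi}, this gives
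\[
\ent_\mu(F^2)\leq12\,\E\cD_F+\ent_{\sigma^N}(G^2)+\ent_{\sigma^N}(q).
\]
By Lemma~\ref{lem:compact}(a), with $\nabla_z=g_N^{-1/4}\nabla_x$, and then by \eqref{e:poincare} and \eqref{e:lsi},
\[
\ent_{\sigma^N}(q)\leq C_S\,\E\big(q+g_N^{-1/3}q^{-1/3}|\nabla_xq|^{4/3}\big)\leq C_S\,g_N^{-1/3}K_N^{4/3}\,\E\cD_F.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Each $I_j$ is a neighbourhood of $\nu_c$, so $J\to\infty$. We claim that $\nu_J/g_J^{1/2}\to\infty$. If $J<N$, then $t>0$ and Theorem~\ref{thm:rg} give $\nu_J>\bg_J^{2/5}$. If $J=N$, then \eqref{e:nuj} gives $s_N=(1+o(1))t/w_N+o(1)$. This proves the claim. In both cases $\nu_J\leq C\bg_J^{2/5}$.

It follows from \eqref{e:nuj} that $\nu_J\sim atL^{2J}(\beta J)^{-\theta}$, and hence that $-\log t\sim2J\log L$. By \eqref{e:chi},
\[
\frac1{\chi_N}\sim\nu_JL^{-2J}\sim a\Big(\frac{2\log L}\beta\Big)^\theta t(-\log t)^{-\theta}.
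\]

For the lower bound, consider the supremum in \eqref{e:LSconvex}. Over $|x|\leq L^{J/2}$ it is at most $(\Gamma^{-1}+o(1))/\nu_J$, by \eqref{e:upper}. Over $|x|>L^{J/2}$ it tends to $0$. Since $\bg_J^{-3/8}=o(1/\nu_J)$, we obtain $\gamma_N^{\LS}\geq(\Gamma-o(1))/\chi_N$.

For the upper bound, fix $\delta>0$ and take $F=X_\Lambda^1$, defined by \eqref{e:X} with $j=N$. Since $\bar\psi=0$, we have $\E(F|\cF_k)=x_\Lambda^1$, and so $\var(F)\geq L^{-2N}\chi_N$. Moreover, $L^{2N}\E|\nabla F|^2=\E\,\Theta(x_b)$ with $\Theta$ bounded. Let $B\in\cB_J$ contain $b$. Proposition~\ref{prop:corrector} gives $\E(\Theta(x_b)|\cF_J)\leq\Gamma+\delta$ on the event $|x_B|\leq L^{J/2}$. The probability of this event tends to $1$ by Lemma~\ref{lem:convex}. Thus $\gamma_N\leq(\Gamma+\delta+o(1))/\chi_N$. As $\delta$ is arbitrary and $\gamma_N^{\LS}\leq\gamma_N$, the proof is complete. \qed

\subsection{Proof of Theorem~\ref{thm:window}}

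By Theorem~\ref{thm:rg}, the endpoints of $I_{N+1}$ lie on either side of $\nu_c$, at a distance much larger than $w_N$. Hence $J=N$ for large $N$, and $s_N\to s$. By \eqref{e:UN}, $\sigma^N\to\sigma_s$ in total variation. Recall also that $g_N\sim1/(\beta N)$.

For the lower bounds, set $\vartheta_N(z)=\min\{1,1/(\Gamma\|\cA_N(g_N^{-1/4}z)\|)\}$. Then $\frac12\leq\vartheta_N\leq1$, and $\vartheta_N\to1$ locally uniformly by \eqref{e:upper}. By \eqref{e:CS},
\[
\sigma^N(\vartheta_N|\nabla G|^2)\leq\Gamma^{-1}g_N^{-1/2}L^{2N}\mu(|\nabla F|^2).
\]
Since $\bg_N^{-3/8}=o(g_N^{-1/2})$, Lemmas~\ref{lem:window} and~\ref{lem:compact}(b) give both lower bounds.

For the upper bounds, let $G$ be smooth and constant outside a compact set. Fix $\delta>0$ and take $F=G(g_N^{1/4}X_\Lambda)$. The terms $\psi(\varphi|_b)$ are bounded, and given $\cF_k$ they are independent and centred. Hence $\E|X_\Lambda-x_\Lambda|^2\leq C_\delta L^{-2N}$. It follows that $\var_\mu(F)\to\var_{\sigma_s}(G)$ and $\ent_\mu(F^2)\to\ent_{\sigma_s}(G^2)$.

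The matrix $\mathcal M=(\langle DX_\Lambda^\alpha,DX_\Lambda^{\alpha'}\rangle)_{\alpha,\alpha'}$ is bounded uniformly in $N$. Therefore
\[
g_N^{-1/2}L^{2N}\mu(|\nabla F|^2)=\E\big(\nabla G(z)\cdot\mathcal M\,\nabla G(z)\big)+o(1)\leq(\Gamma+\delta)\,\sigma_s(|\nabla G|^2)+o(1).
\]
In the last step we conditioned on $x_\Lambda$, which is $O(g_N^{-1/4})$ on the support of $\nabla G$, and used Proposition~\ref{prop:corrector}. Optimising over $G$ and letting $\delta\to0$ completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:uniform}}

By \eqref{e:trivial}, only the first inequality needs proof. Since $\nu\geq\nu_c$, we have $\nu_J\geq-C\bg_J$. If $\nu_J\geq g_J^{1/2}$, the claim follows from Lemma~\ref{lem:convex}, because $\cA_J\leq2$, and $\nu_J\leq C\bg_J^{2/5}$ when $J>0$.

Otherwise $J=N$ and $|s_N|\leq1$. Then Lemma~\ref{lem:window}, Lemma~\ref{lem:compact}(a) and \eqref{e:CS} give $1/\gamma_N^{\LS}\leq CL^{2N}g_N^{-1/2}$. By \eqref{e:UN}, the density of $\sigma^N$ is bounded below on the unit ball. Hence $\chi_N=L^{2N}g_N^{-1/2}\var_{\sigma^N}(z^1)\geq cL^{2N}g_N^{-1/2}$. \qed

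\appendix

\section{Entropy estimates}

We use the following standard facts; see \cite{BGL}. If $\nabla^2U\geq\lambda>0$, the measure proportional to $e^{-U}$ has log-Sobolev constant at least $\lambda$ (Bakry--\'Emery). Adding a function $\phi$ to $U$ changes this constant by a factor at most $e^{\sup\phi-\inf\phi}$ (Holley--Stroock). Log-Sobolev inequalities tensorise. If $\pi(f)=1$, then $\pi(fY)\leq\ent_\pi(f)+\log\pi(e^Y)$ (the entropy inequality).

We also use the above-tangent lemma of Cordero-Erausquin \cite{CE}, in the form given in \cite[Sections~1 and~5]{BK}. The statement below follows from it by bounding the value at the optimal transport displacement by the supremum over $w$.

\begin{theorem}\label{thm:tangent}
Let $\pi\propto e^{-U}$ be a probability measure on a Euclidean space, with $U$ smooth. Suppose that $U(x+w)-U(x)-\nabla U(x)\cdot w\geq\mathsf c(x,w)$ for all $x,w$. Then, for test functions $f$ with $\inf f>0$,
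\begin{equation}
\ent_\pi(f)\leq\int\sup_w\big(-w\cdot\nabla\log f(x)-\mathsf c(x,w)\big)\,f(x)\,\pi(dx).
\end{equation}
\end{theorem}

\begin{lemma}\label{lem:compact}
Let $\sigma^N\propto e^{-U_N}$ on $\R^n$, where $U_N$ is smooth and even, $U_N(0)=0$, and $\nabla^2U_N\geq\frac12|z|^2-S$.
\begin{enumerate}
\item[(a)] The log-Sobolev constant of $\sigma^N$ is at least $c_S>0$, and $\ent_{\sigma^N}(f)\leq C_S\,\sigma^N(f+f^{-1/3}|\nabla f|^{4/3})$ for $f\geq0$.
\item[(b)] Suppose that $U_N\to\frac14|z|^4+\frac s2|z|^2$ and $\vartheta_N\to1$ locally uniformly, with $\frac12\leq\vartheta_N\leq1$. Let $\mathcal E_N(G)=\sigma^N(\vartheta_N|\nabla G|^2)$. Then, uniformly in $G$,
\[
\var_{\sigma^N}(G)\leq\frac{1+o(1)}{\gamma_*(s)}\,\mathcal E_N(G),\qquad
\ent_{\sigma^N}(G^2)\leq\frac{2+o(1)}{\gamma_*^{\LS}(s)}\,\mathcal E_N(G).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Adding a bounded function that depends only on $S$ makes $U_N$ uniformly convex. This gives the first claim. The second is Theorem~\ref{thm:tangent} with $\mathsf c(z,w)=c|w|^4-C_S$, applied to $f+\epsilon$ with $\epsilon\downarrow0$.

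(b) Consider any sequence of nonconstant functions. After scaling, it has the form $G_N=c_N+h_N$ with $c_N\geq0$, $\sigma^N(h_N)=0$ and $\mathcal E_N(h_N)=1$. By (a), $\sigma^N(h_N^2\log(2+h_N^2))$ is bounded. By Rellich's theorem, along a subsequence $h_N\to h$ almost everywhere, with $\sigma_s(|\nabla h|^2)\leq1$.

The functions $h_N^2\log(2+h_N^2)$ are uniformly integrable. Indeed, $h'=(|h_N|-r)_+$ has $\|h'\|_2^2\leq C_S/\log r$, and by (a) and H\"older's inequality $\ent(h'^2)\leq C_S(\|h'\|_2^2+\|h'\|_2^{2/3})$. Both bounds tend to $0$ as $r\to\infty$. In particular $\sigma_s(h)=0$ and $\var(G_N)\to\sigma_s(h^2)\leq1/\gamma_*(s)$.

If $c_N\to c_\infty<\infty$, then $\ent(G_N^2)\to\ent_{\sigma_s}((c_\infty+h)^2)\leq2/\gamma_*^{\LS}(s)$. If $c_N\to\infty$, we use $\ent(G_N^2)\leq\sigma^N(\Phi_{c_N}(h_N))$, where
\[
\Phi_c(h)=(c+h)^2\log\frac{(c+h)^2}{c^2}-(c+h)^2+c^2 .
\]
For $c\geq1$ we have $0\leq\Phi_c(h)\leq Ch^2\log(2+h^2)$, and $\Phi_c(h)\to2h^2$ locally uniformly as $c\to\infty$. Thus $\limsup\ent(G_N^2)\leq2/\gamma_*(s)\leq2/\gamma_*^{\LS}(s)$.
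\end{proof}

\section{Proof of Theorem~\ref{thm:rg} and of Lemma~\ref{lem:pi}}\label{app:rg}

\subsection{One step of renormalisation}

In this subsection $u,g,\nu$ stand for $u_j,g_j,\nu_j$, and $+$ stands for $j+1$. We assume that
\begin{equation}\label{e:hyp}
|\nu|\leq2g^{2/5},\qquad\sup|\nabla^5u|\leq Kg^{5/2},\qquad\nabla^2u(x)\geq\nu+\tfrac12g|x|^2,
\end{equation}
where $K$ is a constant to be chosen and $g$ is so small that $Kg^{1/2}\leq1$. Until $K$ is fixed, no other constant depends on it.

Let $r_b=|y|+|\zeta_b|$. Taylor's formula and $\sum_b\zeta_b=0$ give $\nabla^2H_y\geq\frac12$ and
\begin{equation}\label{e:Hlow}
\zeta\cdot\nabla H_y(\zeta)\geq H_y(\zeta)\geq\tfrac14|\zeta|^2+cg\sum_br_b^2|\zeta_b|^2.
\end{equation}
Integration by parts gives $\pi_y(|\zeta|^p\,\zeta\cdot\nabla H_y)=(p+\dim Z)\,\pi_y(|\zeta|^p)$. By induction on even $p$,
\begin{equation}\label{e:mom}
\pi_y(|\zeta|^p)\leq C_p(1+g|y|^2)^{-p/2}.
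\end{equation}
Since $|\nabla^2u(x)|\leq|\nu|+Cg(1+|x|)^3$, we also have
\begin{equation}\label{e:gauss}
\big|H_y(\zeta)-\tfrac12|\zeta|^2\big|\leq Cg^{2/5}(1+|y|+|\zeta|)^3|\zeta|^2.
\end{equation}
In particular, the moments of $\pi_0$ equal those of the standard Gaussian measure on $Z$ up to $O(g^{2/5})$.

Let $\partial$ be the derivative in $y$ in a unit direction, and let $S_p=\partial^pH_y=\sum_b(\partial^pu(y+\zeta_b)-\partial^pu(y))$. The terms linear in $\zeta$ cancel, so
\begin{equation}\label{e:Sp}
|S_1|\leq C\sum_b(gr_b+g^2r_b^2)|\zeta_b|^2,\qquad|S_2|\leq C\sum_b(g+g^2r_b)|\zeta_b|^2,
\end{equation}
and $|S_3|+|S_4|\leq CKg^{5/2}(1+|\zeta|^2)$. By \eqref{e:mom}, in every $L^q(\pi_y)$ with $q<\infty$ and uniformly in $y$,
\begin{equation}\label{e:Snorm}
S_1=O\Big(g+\frac{g|y|}{1+g|y|^2}\Big),\qquad S_p=O(g^{p/2})\quad(1\leq p\leq4).
\end{equation}
Differentiating \eqref{e:rg} gives
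\begin{equation}\label{e:cum}
L^p(\partial^pu_+)(Ly)=M\partial^pu(y)+\sum_{\mathcal P}(-1)^{|\mathcal P|-1}\big\langle S_{|A|}:A\in\mathcal P\big\rangle_y,
\end{equation}
where $\mathcal P$ runs over the partitions of $\{1,\dots,p\}$ and $\langle\cdots\rangle_y$ is the joint cumulant under $\pi_y$. By \eqref{e:Snorm},
\begin{equation}\label{e:scale}
\nabla^pu_+(x)=L^{4-p}\,\nabla^pu(x/L)+O(g^{p/2})\qquad(p=2,3),
\end{equation}
uniformly in $x$. For $p=5$, the first term in \eqref{e:cum} and the term $\pi_y(S_5)$ add up to $\pi_y(\sum_b\partial^5u(y+\zeta_b))$. Thus $\sup|\nabla^5u_+|\leq(K/L+C)g^{5/2}$. We now fix $K=4C$, so that this is at most $\frac34Kg^{5/2}$.

At $y=0$ and in the first coordinate direction, we have $S_1=O(g)$ and
\[
S_2=g\sum_b\big(|\zeta_b|^2+2(\zeta_b^1)^2\big)+O(g^{5/2}).
\]
Under the Gaussian measure, the $n$ sums $\sum_b(\zeta_b^\alpha)^2$ are independent, each with variance $2(M-1)$. Hence $\var(S_2)=2(M-1)(n+8)g^2+O(g^{12/5})$. For $p=4$, \eqref{e:cum} reads $6Mg_+=6Mg-3\var(S_2)+O(g^{5/2})$. Together with \eqref{e:scale}, this gives
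\begin{equation}\label{e:flow}
g_+=g-\beta g^2+O(g^{12/5}),\qquad\nu_+=L^2\nu+O(g).
\end{equation}
In particular, $\sup|\nabla^5u_+|\leq Kg_+^{5/2}$.

The convexity bound is also preserved. For $|x|\leq1/g$, Taylor's formula gives
\[
\nabla^2u_+(x)\geq\nu_++g_+|x|^2-Cg^{5/2}|x|^3\geq\nu_++\tfrac12g_+|x|^2.
\]
For $|x|\geq1/g$, \eqref{e:scale} and \eqref{e:flow} give
\[
\nabla^2u_+(x)\geq\nu_++\tfrac12g_+|x|^2+\tfrac14\beta g^2|x|^2-Cg\geq\nu_++\tfrac12g_+|x|^2.
\]

\medskip

Next let a dot denote the derivative with respect to the initial value $\nu_0$. Up to an additive constant, $\dot u_j(x)=\frac12\mu_{j,x}(\sum_i|\varphi_i|^2)$. Hence, again up to a constant,
\[
\dot u_+(Ly)=M\dot u(y)+\pi_y(T_0),\qquad T_p=\sum_b\big(\partial^p\dot u(y+\zeta_b)-\partial^p\dot u(y)\big).
\]
We claim that, for a suitable constant $K'$, the conditions
\begin{equation}\label{e:hypdot}
\dot\nu>0,\qquad\sup|\nabla^3\dot u|\leq K'g^{3/2}\dot\nu
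\end{equation}
are preserved. By linearity we may take $\dot\nu=1$, and we assume $K'g^{1/2}\leq1$. As above, in every $L^q(\pi_y)$ we have $T_0=O(1)$ and $T_1,T_2=O(K'g^{3/2})$.

The derivative $\partial^p\pi_y(T_0)$ is a signed sum of cumulants $\langle T_{p_0},S_{p_1},\dots,S_{p_r}\rangle_y$ with $p_0+\dots+p_r=p$. For $p=3$, those with $r\geq1$ are $O(g^{3/2})$, independently of $K'$. Thus $\sup|\nabla^3\dot u_+|\leq(LK'+C)g^{3/2}$, and we fix $K'=C$. For $p=2$ and $y=0$, we have $T_0=\frac12|\zeta|^2+O(g^{3/2})$, so that
\[
L^2\dot\nu_+=M-\cov(T_0,S_2)+O(g^{3/2})=M-(M-1)(n+2)g+O(g^{7/5}).
\]
Restoring $\dot\nu$, we obtain
\begin{equation}\label{e:dotflow}
\dot\nu_+=L^2\dot\nu\,\big(1-\theta\beta g+O(g^{7/5})\big).
\end{equation}
Since $L+1<L^2$, the conditions \eqref{e:hypdot} hold for $\dot u_+$.

\subsection{Proof of Theorem~\ref{thm:rg}}

The potential $u_0$ satisfies \eqref{e:hypdot} and the last two conditions in \eqref{e:hyp}. By \eqref{e:flow}, $g_{j+1}^{-1}=g_j^{-1}+\beta+O(g_j^{2/5})$. Inductively, $g_j^{-1}=\bg_j^{-1}+O(\bg_j^{-3/5})$ on $I_j$. So \eqref{e:hyp} holds at scale $j$ on $I_{j+1}$, and the induction continues. This proves~(1), and shows that $\dot\nu_j>0$ on $I_j$.

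Suppose that $I_j$ is an interval and that the range of $\nu_j$ on it contains $[-\bg_j^{2/5},\bg_j^{2/5}]$ in its interior. This is true for $j=0$. Then $I_{j+1}$ is a compact interval in the interior of $I_j$. At its endpoints, $\nu_{j+1}=\pm L^2\bg_j^{2/5}+O(\bg_j)$, so the same property holds for $j+1$. This proves~(2).

Let $a_j=\dot\nu_jL^{-2j}g_j^{-\theta}$. By \eqref{e:flow} and \eqref{e:dotflow}, $a_{j+1}/a_j=1+O(\bg_j^{7/5})$. Hence $|\log(a_j/a_k)|\leq C\bg_k^{2/5}$ on $I_j$ for $k\leq j$. In particular $\dot\nu_j\to\infty$ uniformly, so the intervals $I_j$ shrink to a point $\nu_c$. Each $a_k$ is continuous in $\nu$, so $a_j$ tends to a constant $a>0$, uniformly on $I_j$. At $\nu_c$, iterating $\nu_j=L^{-2}\nu_{j+1}+O(\bg_j)$ gives $|\nu_j|\leq C\bg_j$. Integrating $\dot\nu_j=a_jL^{2j}g_j^\theta$ from $\nu_c$ to $\nu$ gives \eqref{e:nuj}. \qed

\subsection{Proof of Lemma~\ref{lem:pi}}

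Parts (a) and (b) follow from \eqref{e:Hlow}, \eqref{e:mom} and \eqref{e:Snorm}. The convergence in (d) follows from \eqref{e:Hlow} and \eqref{e:gauss}. These two bounds also give $\int e^{-H_{j,y}}\geq c(1+|y|)^{-C}$. The density of $y+\zeta_b$ at $x$ is therefore at most $C(1+|y|)^Ce^{-|x-y|^2/4}$, which is bounded for $|x|\leq R$. The first bound in (c) follows from \eqref{e:Hlow} and \eqref{e:Sp}, because $g_jr+g_j^2r^2\leq Cg_j^{1/2}(1+g_jr^2)$.

For the second bound in (c) we need upper and lower estimates on $u_j$ with the same field-dependent coupling constant. Let $k(r)$ be the largest $k\leq j$ with $rL^{k-j}\bg_k\leq1$, or $0$ if there is none. Set $G(r)=\bg_{k(r)}$. The sequence $L^k\bg_k$ grows by a factor at least $\frac32$ at each step. So $G\leq1$ is nondecreasing and $G(2r)\leq CG(r)$. We claim that
\begin{equation}\label{e:matched}
\nabla^2u_j(x)\geq-\tfrac12+c\,G(|x|)|x|^2,\qquad|\nabla^3u_j(x)|\leq C\,G(|x|)|x|.
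\end{equation}
Let $k=k(|x|)$ and $x'=L^{k-j}x$. Either $|x'|\leq1/\bg_k$ or $u_k=u_0$. In both cases $|\nabla^3u_k(x')|\leq C\bg_k|x'|$. If $k=j$, this and \eqref{e:class} prove the claim. If $k<j$, iterating \eqref{e:scale} gives
\[
\nabla^pu_j(x)=L^{(4-p)(j-k)}\big(\nabla^pu_k(x')+O(\bg_k^{p/2})\big)\qquad(p=2,3).
\]
Here $|x'|\geq1/(L\bg_k)$, so the error terms and $\nu_k$ are negligible, and \eqref{e:matched} follows from \eqref{e:class} at scale $k$.

We have $|y+\tau\zeta_b|\geq cr_b$ for a set of $\tau\in[0,\frac12]$ of measure at least $\frac14$. Taylor's formula and \eqref{e:matched} therefore give
\[
H_{j,y}(\zeta)\geq c\sum_bG(r_b)r_b^2|\zeta_b|^2,\qquad|S_e|\leq C\sum_bG(r_b)r_b|\zeta_b|^2.
\]
Since $G\leq1$ and $|\zeta_b|\leq r_b$, we have $G(r_b)r_b|\zeta_b|^2\leq(G(r_b)r_b^2|\zeta_b|^2)^{3/4}$. Hence $|S_e|\leq CH_{j,y}^{3/4}$. \qed

\end{document}
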